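# Convergent Taylor series in regularity structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Regularity structures describe a solution of $-\Delta u=a(u)\xi$ near a point by a formal power series indexed by multi-indices. We prove that this series converges when $\xi$ is white noise in dimension two or three and $a$ is analytic. Almost surely, at all base points, the renormalised model grows at most exponentially in the homogeneity and every local solution is the sum of its series. The series is a bijection between germs of harmonic functions and germs of solutions. For an arbitrary admissible model, in any dimension $d\ge2$ and in the whole subcritical range, we obtain Gevrey bounds.

## 1. Introduction

The theory of regularity structures [Hai14] describes solutions of singular stochastic PDEs by generalised Taylor expansions. We study these expansions at infinite order for the equation
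$$-\Delta u=a(u)\,\xi \tag{1.1}$$
on $\mathbb R^d$, and we show that for white noise they converge.

For ordinary differential equations such questions are classical. In rough paths they are governed by the factorial decay of iterated integrals [Lyo98], which was conjectured for branched rough paths in [Gub10] and proved in [Boe18]. For stochastic PDEs, the algebraic side of the theory has been built to all orders, on trees [BHZ19] and on multi-indices [OSSW25, LOT23]. In particular, the structure group obtained from post-Lie algebras in [BK23, JZ23] acts on a whole algebra of formal power series. The analytic results [Hai14, LOTT24, HS24], on the other hand, concern a fixed finite order and do not track the dependence of their constants on it.

The multi-index approach rests on the Ansatz
$$u(y)=u(x)+\sum_\beta \mathsf z^\beta\,\Pi_{x\beta}(y), \tag{1.2}$$
whose truncations for (1.1) motivate [JZ23, §5]. Here $\Pi_{x\beta}$ is the recentred model, which depends only on the noise and vanishes at $x$ to order $|\beta|$. The variables $\mathsf z$ are the Taylor coefficients of $a$ and of a solution of the free equation. Formula (1.2) is meant to be a chart of the manifold of all solutions. This picture is presented as informal in [BOT24], and [OST23] describes the analogous series for a quasilinear parabolic equation as "typically divergent".

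We prove that for (1.1) the picture is literally true. Let $\xi$ be white noise in dimension $d\in\{2,3\}$, which are the dimensions where the equation is singular and subcritical. Almost surely there is a constant $C$ such that the renormalised model, with an infrared cut-off, satisfies
$$|\Pi_{x\beta}(y)|\le C^{|\beta|}\,|y-x|^{|\beta|}$$
for all $\beta$, all $y$ and all $x$ in the unit ball. For every analytic $a$, every local solution equals the absolutely convergent series (1.2) near each point. Conversely, every harmonic germ gives rise to a solution in this way. This is Theorem 6.4. Thus solutions which are only Hölder continuous are analytic with respect to the model. A by-product is strong unique continuation for (1.1); for the linear Anderson operator in dimensions one and two this was obtained in [Moe25] by different methods.

Part of the argument is deterministic. For any admissible model over a noise of regularity $\rho-2$ with $0<\rho<1$, Theorems 6.1 and 6.2 give bounds of Gevrey type on the model and on the remainder.

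The difficulty is the following. Each integration in the model is a Green operator from which a Taylor polynomial of some large degree $\tau$ has been removed. This is the operator behind Carleman estimates with weight $|y-x|^{-\tau}$, see [JK85, KT01]. It gains only a factor $\tau^{-1}$, whereas the noise costs $\tau^{2-\rho}$. To obtain convergence we remove this loss completely, in the presence of coefficients which may depend on the noise in any way. In dimension three there is no margin: after renormalisation, two consecutive noises produce a potential of size exactly $\tau$.

Several ideas come from other subjects. Our main norm adapts to modelled distributions the Bourgain-type spaces of [HT13]. The use of randomness to improve operator bounds near a characteristic surface goes back to [Bou02]. The summation of losses over a tree is in the spirit of Siegel's treatment of small divisors [Sie42]. We do not claim that the Gevrey exponent is optimal, and we do not treat parabolic equations.

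The sections are arranged as follows.

In Section 2 we recall the local calculus of modelled distributions and study the recentred Green operator in polar coordinates.

In Section 3 we reduce the estimate of an arbitrary tree to the bound (3.1) on products of Green operators.

In Section 4 we isolate three operator bounds, Assumption 4.1, under which (3.1) holds without loss. In Section 5 we verify them for white noise.

In Section 6 we apply these results to the series (1.2).

## 2. The recentred Green operator

### 2.1. Modelled distributions

We fix $d\ge2$ and $0<\alpha<\rho<1$, with $\rho$ irrational. The noise has regularity $\rho-2$, and $\alpha$ will serve to grade the series (1.2). Let $G$ be the Newtonian kernel, so that $-\Delta G=\delta$.

We use the regularity structure of [Hai14, BHZ19] for (1.1), in which $\Xi$ has degree $\rho-2$. Solutions take values in the sector spanned by products of the $X_i$ and of symbols $\mathcal I(\Xi\mathfrak t)$, with $\mathfrak t$ in the same sector. Apart from $\mathbf 1$ and $\mathcal I(\Xi)$, its symbols have degree at least $\min(1,2\rho)$. We fix $\gamma\in(2-\rho,2)$ which is not a degree. We also fix a model, admissible for an even kernel $K$ as in [Hai14, §5] which equals $G$ on a large ball. Only finitely many symbols will be used. Constants may depend on these parameters and on the norm of the model on a fixed large ball.

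Let $\mathcal D$ denote the modelled distributions of order $\gamma$ in this sector which are polynomial-valued outside $B(0,5)$. Products are truncated at degree $\gamma$, and smooth functions are identified with their Taylor lifts. For $U\in\mathcal D$ we write $u$ for the coefficient of $\mathbf 1$, and likewise for other letters. We write $U'$ for the coefficient of $\mathcal I(\Xi)$, and $|U(y)|_\eta$ for the norm of the component of degree $\eta$. The renormalised product with the noise is the reconstruction
$$\xi\diamond U:=\mathcal R(\Xi U).$$

For a ball $B$ of radius $\ell$ we set
$$\|U\|_B:=\sup_{y\in B,\ \eta}\ell^\eta|U(y)|_\eta+\ell^\gamma\sup_{y\ne z\in B,\ \eta}\frac{|U(y)-\Gamma_{yz}U(z)|_\eta}{|y-z|^{\gamma-\eta}},$$
which increases with $B$. Fix an even integer $k_0>2+d/2$. For a distribution $\phi$ and $B=B(y,\ell)$, let $|\phi|_B$ be the $H^{-k_0}$ norm of $\phi(y+\ell\,\cdot)$ on the unit ball.

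**Proposition 2.1.** *Let $B=B(y,\ell)$ have radius at most $10$ or be disjoint from $B(0,5)$. In points 3 and 4, let $U$ be supported in $B(0,5)$.*

1. *We have $\|UV\|_B\lesssim\|U\|_B\|V\|_B$. The composition $a(U)$ is linear and multiplicative in $a$. For a fixed $k_1$ it satisfies $\|a(U)\|_B\le C(\|U\|_B)\|a\|_{C^{k_1}}$, the last norm being taken on an interval containing $u(B)$.*
2. *If $U(y)$ has no component of degree less than $\eta\le\gamma$, then $\|U\|_{\lambda B}\lesssim\lambda^\eta\|U\|_B$ for $\lambda\le1$.*
3. *The product $\xi\diamond U$ is local and commutes with multiplication by smooth functions. Moreover $|\xi\diamond U|_{B/2}\lesssim\ell^{\rho-2}\|U\|_B$.*
4. *Suppose that $-\Delta w=\xi\diamond U+\phi$ in $B$, with $\phi$ bounded. There is a unique $W\in\mathcal D$ above $w$ such that $W-\mathcal I(\Xi U)$ is polynomial-valued. We call it the lift of $w$. It satisfies*
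$$\|W\|_{B/4}\lesssim\ell^\rho\|U\|_B+\ell^2\|\phi\|_{L^\infty(B)}+|w|_B .$$

*Proof.* Point 1 is the rescaled form of [Hai14, Theorems 4.7 and 4.16]. Point 2 follows by comparing $U(z)$ with $\Gamma_{zy}U(y)$. Point 3 is the local reconstruction theorem [Hai14, Theorem 3.10 and Lemma 6.7].

For point 4, take a cut-off $\vartheta$ at scale $\ell$, equal to $1$ on $B/2$ and supported in $3B/4$. By [Hai14, Theorem 5.12], $w_1:=K*(\vartheta\,\xi\diamond U)$ has a lift of order $\gamma+\rho$ with Hölder seminorm $\lesssim\ell^{-\gamma}\|U\|_B$. By point 3, the oscillation of $w_1$ on $B$ is $\lesssim\ell^\rho\|U\|_B$. The non-polynomial coefficients of the lift are those of $\vartheta U$. The polynomial ones are then controlled by the equivalence of norms on polynomials of degree two. Hence $\|W_1-w_1(y)\|_B\lesssim\ell^\rho\|U\|_B$.

Since $\gamma<2$, the Dirichlet solution $w_2$ of $-\Delta w_2=\phi$ satisfies $\|W_2\|_{B/2}\lesssim\ell^2\|\phi\|_\infty$. The function $w-w_1+w_1(y)-w_2$ is harmonic on $B/2$, and interior estimates give the bound. Uniqueness holds because a polynomial-valued modelled distribution is determined by its coefficient of $\mathbf 1$. ∎

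A *solution* of (1.1) on an open set is an element $U\in\mathcal D$ such that $-\Delta u=\xi\diamond a(U)$ and $U$ is the lift of $u$. This is the usual notion, see [Hai14, BCCH21].

### 2.2. Polar coordinates

Fix $\chi\in C_c^\infty(B(0,1))$, equal to $1$ on an open set $\Omega$, and a base point $x\in B(0,1)$. All constants in Sections 2–4 are uniform in $x$. Put $r=r(y)=|y-x|$. Let $\chi_0$ be a smooth function of $r$, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$.

Using $\log r$ as a coordinate, we identify $M:=\mathbb R^d\setminus\{x\}$ with the cylinder $\mathbb R\times S^{d-1}$. We use its product metric, its Laplacian $\Delta_M$ and its measure $dm=r^{-d}dy$. The norm of $L^p(M,m)$ is $\|\cdot\|_p$. For $h\le1/2$ and $U\in\mathcal D$ on $M$, set
$$B_h(y):=B(y,h\,r(y)),\qquad\|U\|_{p,h}:=\big\|\,y\mapsto\|U\|_{B_h(y)}\big\|_p,\qquad\|U\|_{(\sigma)}:=\|r^{-\sigma}U\|_{\infty,1/2}.$$
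Let $\mathcal E_\sigma$ be the space where the last norm is finite. Point 1 of Proposition 2.1 gives $\|UV\|_{(\sigma+\sigma')}\lesssim\|U\|_{(\sigma)}\|V\|_{(\sigma')}$. Covering balls by smaller ones gives, for $h\le1/4$,
$$\|U\|_{2,2h}\lesssim\|U\|_{2,h},\qquad\|U\|_{(0)}\lesssim h^{-2-d/2}\|U\|_{2,h}. \tag{2.1}$$
With $J:=(1-h^2\Delta_M)^{k_0/2}$, the Sobolev embedding and the localisation of Sobolev norms give
$$\|f\|_{2,h}\lesssim\|Jf\|_2,\qquad\|J^{-1}\phi\|_2\asymp\big\|\,y\mapsto|\phi|_{B_h(y)}\big\|_2. \tag{2.2}$$

A *multiplier* is a function of the frequency $\omega\in\mathbb R$ dual to $\log r$ and of the degree $n\in\mathbb N$ of spherical harmonics. The conjugated Laplacian $-r^{2-s}\Delta r^s$ is the multiplier
$$\mathcal L_s=(n-s-i\omega)(n+d-2+s+i\omega). \tag{2.3}$$
Fix $\kappa$ with $1/\kappa\in\mathbb N$ and $4\kappa<\min(\alpha,\rho-\alpha)$, and put $\Sigma:=\kappa(\mathbb N+\frac12)$. For $s\in\Sigma$ the inverse $R_s:=\mathcal L_s^{-1}$ satisfies $|R_s|\lesssim1/s$. Given $\tau\ge10$, we always write
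$$h:=1/\tau,\qquad Q_\lambda:=\mathbb 1\{|\omega|+|n-\tau|\le\lambda\},\qquad P:=Q_{4\tau}.$$

### 2.3. The operators $T_s$ and $I_\tau^\pm$

On the cylinder the noise is $\zeta:=r^{2-\rho}\chi_0\,\xi$, and $\zeta\diamond V:=r^{2-\rho}\chi_0\,\xi\diamond V$. For $s\in\Sigma$, the function $w=r^sR_s(\zeta\diamond V)$ solves $-\Delta w=\xi\diamond(r^{s-\rho}\chi_0V)$ on $M$. We define $T_sV$ as $r^{-s}$ times the lift of $w$.

**Lemma 2.2.** *If $s\in\Sigma$, $s\le2\tau$ and $\|V\|_{2,h}<\infty$, then*
$$\|P(\zeta\diamond V)\|_2\lesssim\tau^{2-\rho}\|V\|_{2,h}, \tag{2.4}$$
$$\|T_sV-PR_s(\zeta\diamond V)\|_{2,h}\lesssim\tau^{-\rho}\|V\|_{2,h}, \tag{2.5}$$
$$\|T_sV\|_{2,h}\lesssim s^{-1}\tau^{2-\rho}\|V\|_{2,h}. \tag{2.6}$$

*Proof.* Let $\phi=\zeta\diamond V$. Point 3 of Proposition 2.1 and (2.2) give $\|J^{-1}\phi\|_2\lesssim h^{\rho-2}\|V\|_{2,h}$. Since $JP$ is bounded, (2.4) follows.

Let $w=(1-P)R_s\phi$. Outside the range of $P$ we have $|R_s|\lesssim h^2$, so that $\|J^{-1}w\|_2\lesssim h^\rho\|V\|_{2,h}$. Moreover
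$$-\Delta(r^sw)=\xi\diamond(r^{s-\rho}\chi_0V)-r^{s-2}P\phi .$$
Since $sh\le2$, we have $\|r^{\pm s}\|_{B_h(y)}\lesssim r(y)^{\pm s}$. Point 4 of Proposition 2.1 therefore gives
$$\|T_sV-PR_s\phi\|_{B_{h/4}(y)}\lesssim h^\rho\|V\|_{B_h(y)}+h^2\|P\phi\|_{B_h(y)}+|w|_{B_h(y)}.$$
Taking the $L^2$ norm in $y$ and using (2.1), (2.2) and (2.4) proves (2.5). The bound (2.6) follows from the first two. ∎

For $\tau\ge\alpha$ and a sign $\pm$, choose $s\in\Sigma$ with $|s-\tau|\le\kappa/2$ such that the integers below $s$ are the integers $<\tau$ for the sign $-$, and the integers $\le\tau$ for the sign $+$. We define
$$I^\pm_\tau U:=r^s\,T_s(r^{\rho-s}\chi U). \tag{2.7}$$

**Lemma 2.3.** *If $|\sigma-(\tau-\alpha)|\le\kappa$, then*
$$\|I^\pm_\tau U\|_{(\tau)}\lesssim(1+\tau)^C\|U\|_{(\sigma)}.$$
*Moreover, $I_\tau^-U$ is the lift of the unique solution of $-\Delta w=\chi\,\xi\diamond U$ on $M$ which is $O(r^\tau)$ at $x$ and $o(r^\tau)$ at infinity. The same holds for $I^+_\tau$ with $O$ and $o$ exchanged.*

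*Proof.* Let $\|U\|_{(\sigma)}=1$. For $t\in\{s-\kappa,s,s+\kappa\}$ put $W_t:=r^tT_t(r^{\rho-t}\chi U)$. Since $\rho+\sigma-t\in[\kappa,2]$, we have $\|r^{\rho-t}\chi U\|_{2,1/2}\lesssim1$. By (2.6) and (2.1), $\|W_t\|_{(t)}\lesssim(1+\tau)^C$.

The difference $w_s-w_{s+\kappa}$ is harmonic on $M$ and is $O(r^s+r^{s+\kappa})$. It is therefore zero or a homogeneous harmonic polynomial of degree in $(s,s+\kappa)$. Its size is $\lesssim(1+\tau)^C$, as we see at $r=1$. By the choice of $s$, its degree is $\ge\tau$, and $>\tau$ for the sign $+$. Since $s+\kappa>\tau$, this gives the bound and the behaviour of $W_s$ for $r\le1$. The comparison with $W_{s-\kappa}$ gives them for $r\ge1$. Uniqueness follows from Liouville's theorem. ∎

## 3. Estimates on trees

### 3.1. Products of Green operators

From now on $\epsilon:=1/200$ and $\Sigma_\tau:=\{s\in\Sigma:|s-\tau|\le2\tau^\epsilon\}$. We call $F$ a *coefficient* if it vanishes for $r\ge2$ and $\|F\|_{(\kappa)}\le1$.

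We say that the model has *loss* $\varpi\ge0$ if, for all large integers $\tau$, all $m$, all $s_j\in\Sigma_\tau$ and all coefficients $F_j$,
$$\|T_{s_m}F_m\cdots T_{s_1}F_1V\|_{2,h}\le\tau^C(C\tau^\varpi)^m\|V\|_{2,h}. \tag{3.1}$$
By (2.6), every model has loss $1-\rho$.

### 3.2. Weighted trees

A *weighted tree* is a finite rooted tree with two kinds of vertices.

- A *leaf* $v$ has no children. It carries a degree $|v|>0$ and an element $W_v\in\mathcal E_{|v|}$.
- A *node* $v$ has any number of children $w$, possibly none. It carries a sign and an element $A_v\in\mathcal E_0$. We set
$$|v|:=\alpha+\sum_w|w|,\qquad W_v:=I^\pm_{|v|}\Big(A_v\prod_wW_w\Big).$$

**Proposition 3.1.** *Suppose that the model has loss $\varpi$. For a weighted tree with $N$ vertices, $k$ nodes and root $o$ of degree $\tau$,*
$$\|W_o\|_{(\tau)}\le C^{N+\tau}(1+\tau)^{\varpi k}\prod_{\rm nodes}\|A_v\|_{(0)}\prod_{\rm leaves}\|W_v\|_{(|v|)}.$$

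*Proof.* Consider first a chain of nodes $v_1,\dots,v_m$, each a child of the next, whose degrees $\tau_j$ lie in $[t,t+t^\epsilon]$ for a large integer $t$. Let $s_j$ be the corresponding exponents in (2.7), and put $\tau_0=s_0=0$. Let $A_j$ be the product of $A_{v_j}$ and of the $W_w$ over the children $w\ne v_{j-1}$ of $v_j$. Then $A_j\in\mathcal E_{\sigma_j}$ with $\sigma_j=\tau_j-\tau_{j-1}-\alpha$.

With $V_0=\mathbf 1$ and $V_j=r^{-s_j}W_{v_j}$, we have $V_j=T_{s_j}(F_jV_{j-1})$, where
$$F_j=r^{b_j}\chi\,r^{-\sigma_j}A_j,\qquad b_j=\rho-\alpha+(\tau_j-s_j)-(\tau_{j-1}-s_{j-1})\in[3\kappa,2].$$
Thus $F_j$ is a coefficient up to a factor $C\|A_j\|_{(\sigma_j)}$, and $\|F_1\|_{2,1/t}\lesssim\|A_1\|_{(\sigma_1)}$. We bound $V_{m-1}$ by (2.6), (3.1) and (2.1). For the last step we apply Lemma 2.3 with $\sigma=\sigma_m+s_{m-1}$. This gives
$$\|W_{v_m}\|_{(\tau_m)}\le t^C(Ct^\varpi)^m\prod_j\|A_j\|_{(\sigma_j)}. \tag{3.2}$$

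Now fix a large integer $t_0$ and put $t_{i+1}=t_i+\lfloor t_i^\epsilon\rfloor$. By Lemma 2.3, a node of degree less than $t_0$ costs a constant. Since $t_{i+1}\le2t_i$, a node with degree in $[t_i,t_{i+1})$ has at most one child with degree in that interval. Such nodes therefore split into maximal chains. The subtrees below the top vertices of these chains are disjoint, so there are at most $\tau/t_i$ chains.

We apply (3.2) to all chains. The products cost $C^N$, and the factors $t_i^C$ contribute at most
$$\exp\Big(C\tau\sum_i\frac{\log t_i}{t_i}\Big).$$
The series converges, because $\int^\infty t^{-1-\epsilon}\log t\,dt<\infty$. ∎

## 4. A Carleman estimate without loss

In this section $\gamma=7/4$ and $\rho\ge\theta:=\frac12-\epsilon$. The integer $\tau$ is large, $s\in\Sigma_\tau$, and
$$L:=\tau^{1/10},\qquad\nu:=\tau/L=L^9,\qquad Q:=Q_L,\qquad D:=\tau^\epsilon+|\omega|+|n-\tau|.$$

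### 4.1. Three operator bounds

Let $S_\mu:=\psi(\sqrt{-\Delta_M}/\mu)$, where $\psi$ is smooth, even, equal to $1$ near $0$ and supported in $[-\frac12,\frac12]$. Then $S_\mu1=1$. For $\mu\ge1$, the kernel of $S_\mu$ has the standard bounds $|\nabla^jS_\mu(y,z)|\lesssim_{j,N}\mu^{d+j}(1+\mu\,{\rm dist}(y,z))^{-N}$, see [CGT82]. Hence, for $0\le\eta\le1$ and $1\le\mu\le\tau$,
$$|e|\le{\rm dist}(y,\cdot)^\eta\quad\Longrightarrow\quad\|S_\mu e\|_{B_h(y)}\lesssim\mu^{-\eta}. \tag{4.1}$$

A bounded function $g$ has *frequency at most $\mu$* if its spectrum lies in $\{|\omega|+n\le\mu\}$. This is the case for $S_\mu e$. A product of spherical harmonics of degrees $n$ and $n'$ only contains degrees between $|n-n'|$ and $n+n'$. Therefore
$$gQ_\lambda=Q_{\lambda+\mu}\,g\,Q_\lambda,\qquad Q_\lambda g=Q_\lambda\,g\,Q_{\lambda+\mu}. \tag{4.2}$$

We need one reference element with non-zero derivative along $\mathcal I(\Xi)$. Put
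$$s_*:=\kappa/2,\qquad z_*:=r^\kappa\chi_0,\qquad Z:=T_{s_*}z_*,\qquad Y:=Z-S_\nu z .$$
Then $\|Z\|_{(0)}\lesssim1$ by (2.6) and (2.1), and $Z'=r^{\kappa-\rho}$ for $r\le2$.

In the following assumption distributions act by multiplication, and the norms are operator norms on $L^2(M)$.

**Assumption 4.1.** *There is $C$ such that, for all large integers $\tau$, all $x\in B(0,1)$, all $s\in\Sigma_\tau$ and all $1\le\lambda\le5\tau$:*

1. $\|Q_\lambda\zeta Q_\lambda\|\le C\lambda\tau^{1/2+\epsilon}$;
2. $\|Q_{2L^2}(\zeta\diamond Y)Q_{2L^2}\|\le C\tau^{1+\epsilon}L^{-1/2}$;
3. *the operator $f\mapsto Q_{2L}(\zeta\diamond T_sQ_{2L}f)$ has norm at most $C\tau$.*

We suppose for the rest of the section that it holds.

### 4.2. A norm adapted to the characteristic set

Set
$$\|V\|_X:=\|D^{1/2}Pv\|_2+\tau^{1/2}\|V-Pv\|_{2,h}.$$
The projections $QV:=Qv$ and $Q^\perp V:=V-Qv$ are contractions of $X$. By (2.2),
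$$\|V\|_{2,h}\lesssim\|V\|_X\lesssim\tau^{1/2}\|V\|_{2,h},\qquad\|Q^\perp V\|_{2,h}\lesssim L^{-1/2}\|V\|_X. \tag{4.3}$$
From (2.3) we read
$$|R_s|\lesssim\tau^{-1}\min(1,\tau^\epsilon/D). \tag{4.4}$$
Below, norms of operators containing $T_s$ are taken on $X$. The other operator norms are taken on $L^2(M)$.

**Lemma 4.2.** *Let $\|F\|_{\infty,h}<\infty$ and $\mathcal B(F):=D^{-1/2}P(\zeta\diamond F)PD^{-1/2}$. Then*
$$\|P(\zeta\diamond F)P\|\lesssim\tau^{3/2+\epsilon}\|F\|_{\infty,h}, \tag{4.5}$$
$$\|T_sF\|\lesssim\tau^{\epsilon-1}\|\mathcal B(F)\|+\tau^{2\epsilon}\|F\|_{\infty,h}, \tag{4.6}$$
$$\|Q^\perp T_sFQ^\perp\|\lesssim\tau^{\epsilon-1}\|(1-Q)\mathcal B(F)(1-Q)\|+\tau^{2\epsilon}L^{-1/2}\|F\|_{\infty,h}, \tag{4.7}$$
$$\|QT_sFQ\|\lesssim\tau^{\epsilon-1}\|Q\mathcal B(F)Q\|. \tag{4.8}$$

*Proof.* The bound (4.5) follows from (2.4). By (2.5) and (4.4),
$$\|T_s(FV)\|_X\lesssim\tau^{\epsilon-1}\|D^{-1/2}P\,\zeta\diamond(FV)\|_2+\tau^\epsilon\|F\|_{\infty,h}\|V\|_{2,h}.$$
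In the first term write $V=Pv+(V-Pv)$. The first part gives $\mathcal B(F)$. By (2.4), the second contributes at most $C\tau^{\epsilon-1}\tau^{3/2+\epsilon}\tau^{-1/2}\|F\|_{\infty,h}\|V\|_X$. This proves (4.6).

For (4.7), the contribution of $V-Pv$ gains $L^{-1/2}$ because $D\ge L$ on the range of $1-Q$. The last term gains the same factor by (4.3). For (4.8), only the term with $\mathcal B(F)$ is present. ∎

**Lemma 4.3.** *Let $g$ have frequency at most $\mu\le\tau$, with $\|g\|_{\infty,h}\le1$. Then*
$$\|T_sg\|\lesssim\tau^{2\epsilon}(1+\mu\tau^{-1/2}).$$
*If $\mu\le L$, then also $\|QT_sgQ\|+\|Q^\perp T_sgQ^\perp\|\lesssim\tau^{2\epsilon}L^{-1/2}$.*

*Proof.* By (4.2) and point 1 of the assumption,
$$\|Q_\lambda\,g\zeta\,Q_{\lambda'}\|\lesssim(\lambda+\lambda'+\mu)\tau^{1/2+\epsilon},\qquad1\le\lambda,\lambda'\le4\tau.$$
Decompose $P$ into dyadic pieces, dominated by $Q_\lambda$, on which $D\gtrsim\lambda$. The sum of $(\lambda\lambda')^{-1/2}(\lambda+\lambda'+\mu)$ over all dyadic pairs is $\lesssim\tau^{1/2}+\mu$. If $\mu\le L$, the sum over $\lambda,\lambda'\ge L$ is $\lesssim(\tau/L)^{1/2}$, and $\|Q\mathcal B(g)Q\|\lesssim L\tau^{1/2+\epsilon}$. We conclude by Lemma 4.2. ∎

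### 4.3. Smoothing of the coefficients

The next lemma handles the dependence of the coefficients on the noise.

**Lemma 4.4.** *If $F$ is a coefficient, then $\|T_s(F-S_Lf)\|\lesssim\tau^{4\epsilon}L^{-1/2}$.*

*Proof.* Put $c:=r^{\rho-\kappa}F'$, so that $F'=cZ'$. By the definition of $\|\cdot\|_{(0)}$, the functions $f$, $z$ and $c$ are bounded and $\theta$-Hölder on $M$. For $c$ we use that $\gamma-\rho\ge\theta$, and that every other symbol whose re-expansion contains $\mathcal I(\Xi)$ has degree at least $2\rho$.

Let $g:=S_{L^2}c$ and write
$$F-S_Lf=(S_\nu f-S_Lf)+gY+E .$$
We estimate the three terms in turn.

*The first term.* By (4.1), it is a sum over dyadic $\mu$ between $L$ and $\nu$ of functions of frequency at most $\mu$, with norm $\|\cdot\|_{\infty,h}\lesssim\mu^{-\theta}\le\tau^\epsilon\mu^{-1/2}$. By Lemma 4.3 its contribution is
$$\lesssim\tau^{3\epsilon}\big(L^{-1/2}+(\nu/\tau)^{1/2}\big)\lesssim\tau^{3\epsilon}L^{-1/2}.$$

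*The second term.* Point 2 of Proposition 2.1 and (4.1) give $\|Y\|_{\infty,h}\lesssim\nu^{-\theta}\le\tau^\epsilon(L/\tau)^{1/2}$. In $\mathcal B(gY)$, split $P=Q_{L^2}+(P-Q_{L^2})$ on both sides. By (4.5), the terms containing $P-Q_{L^2}$ have norm
$$\lesssim L^{-1}\,\tau^{3/2+\epsilon}\,\tau^\epsilon(L/\tau)^{1/2}=\tau^{1+2\epsilon}L^{-1/2}.$$
The remaining term is $\lesssim\tau^{1+\epsilon}L^{-1/2}$ by (4.2) and point 2 of the assumption. Then (4.6) gives $\|T_s\,gY\|\lesssim\tau^{3\epsilon}L^{-1/2}$.

*The third term.* For $y\in M$ let $E_y:=F-f(y)-c(y)(Z-z(y))$. It is bounded in $\mathcal E_0$, and $E_y(y)$ has no component of degree less than $2\theta$. By point 2 of Proposition 2.1, $\|E_y\|_{B_h(y)}\lesssim h^{2\theta}$ and $|e_y|\lesssim{\rm dist}(y,\cdot)^{2\theta}$. Since
$$E=E_y-S_\nu e_y+(c(y)-g)Y,$$
we obtain from (4.1)
$$\|E\|_{\infty,h}\lesssim\nu^{-2\theta}+L^{-2\theta}\nu^{-\theta}\lesssim\tau^{2\epsilon}(L\tau)^{-1/2}.$$
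By (4.5) and (4.6), $\|T_sE\|\lesssim\tau^{1/2+2\epsilon}\|E\|_{\infty,h}\lesssim\tau^{4\epsilon}L^{-1/2}$. ∎

### 4.4. Iteration

**Theorem 4.5.** *Under Assumption 4.1, the model has loss $0$.*

*Proof.* Put $\mathbf T_j:=T_{s_j}F_j$, $g_j:=S_Lf_j$, $\Lambda:=\tau^{2\epsilon}$ and $\delta:=\tau^{4\epsilon}L^{-1/2}$. Note that $\Lambda^2\delta=\tau^{-1/100}\le1$. Lemmas 4.3 and 4.4 give
$$\|\mathbf T_j\|\lesssim\Lambda,\qquad\|Q\mathbf T_jQ\|+\|Q^\perp\mathbf T_jQ^\perp\|\lesssim\delta. \tag{4.9}$$

For $f$ in the range of $Q$, (4.2) gives
$$QT_{s_j}g_jT_{s_{j-1}}g_{j-1}f=R_{s_j}Q\,g_j\,Q_{2L}\big(\zeta\diamond T_{s_{j-1}}Q_{2L}\,g_{j-1}f\big).$$
By (4.4), $\|D^{1/2}R_{s_j}\|\lesssim\tau^{\epsilon/2-1}$. By point 3 of the assumption, the $X$-norm of this expression is then $\lesssim\tau^{\epsilon/2}\|f\|_2\le\|f\|_X$. Together with Lemma 4.4, this yields
$$\|Q\mathbf T_j\mathbf T_{j-1}Q\|\lesssim1+\Lambda\delta\lesssim1.$$
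Inserting $Q+Q^\perp$ between the two factors and using (4.9), we also find $\|Q\mathbf T_j\mathbf T_{j-1}Q^\perp\|\lesssim\Lambda\delta$.

Let $V_j:=\mathbf T_j\cdots\mathbf T_1V$, $p_j:=\|QV_j\|_X$ and $q_j:=\Lambda^{-1}\|Q^\perp V_j\|_X$. We have proved that
$$p_j\lesssim p_{j-2}+\Lambda^2\delta\,q_{j-2},\qquad q_j\lesssim p_{j-1}+\delta\,q_{j-1}.$$
Hence $p_j+q_j\le C^{j+1}\Lambda\|V\|_X$. By (4.3), this is (3.1) with $\varpi=0$. ∎

## 5. White noise

Let $\xi$ be white noise on $\mathbb R^d$ with $d\in\{2,3\}$, and let $0<\alpha<2-d/2$. We take $\gamma=7/4$ and an irrational $\rho\in(\alpha,2-d/2)$ with $\rho>2-d/2-\epsilon$. Let $\xi_\varepsilon$ be a mollification of $\xi$ by an even kernel. The BPHZ lifts of $\xi_\varepsilon$ converge in probability to an admissible model [HS24], and this is the model we use.

On the cylinder we have $\zeta=\varrho\,\mathsf w$, where $\mathsf w:=r^{d/2}\xi$ is white noise on $(M,m)$ and
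$$\varrho:=r^b\chi_0,\qquad b:=2-d/2-\rho>0.$$
In particular $\varrho\in L^2\cap L^\infty$.

### 5.1. The renormalised two-step operator

We denote by $A(y,z)$ the kernel of a multiplier $A$ with respect to $m$. Double Wiener integrals are written with $:\!\mathsf w(dy)\mathsf w(dz)\!:$.

**Lemma 5.1.** *For $s\in\Sigma$ there is a deterministic function $m_s$, with $\|m_s\|_\infty\lesssim1+s$, such that for real $f,g\in H^{k_0}(M)$, almost surely,*
$$\langle\zeta\diamond T_sf,g\rangle=\iint(\varrho g)(y)\,R_s(y,z)\,(\varrho f)(z):\!\mathsf w(dy)\mathsf w(dz)\!:+\int m_sfg\,dm .$$

*Proof.* Both sides are continuous in $f$ and $g$: the left one by Lemma 2.2, and the right one in $L^2(\mathbb P)$. We may therefore take $f,g\in C^\infty_c(M)$.

Let $\varphi:=r^{s-\rho}\chi_0f$, and let $W$ be the lift of $G*(\varphi\xi)$. Its non-polynomial components are multiples of $\mathcal I(\Xi)$ and $\mathcal I(X_i\Xi)$. In the mollified BPHZ model,
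$$\Pi_y(\Xi\mathcal I(\Xi))(y)=-C_\varepsilon:=-\mathbb E[\xi_\varepsilon\,K*\xi_\varepsilon],\qquad\Pi_y(\Xi\mathcal I(X_i\Xi))(y)=0,$$
the second identity by evenness. Hence $\xi_\varepsilon\diamond W_\varepsilon=\xi_\varepsilon\,G*(\varphi\xi_\varepsilon)-C_\varepsilon\varphi$. The expectation of this expression tends to $0$, again by evenness. So $\xi\diamond W$ is the double Wiener integral with kernel $G(y-z)\varphi(z)$.

Let $G_{<s}(\cdot,z)$ be the Taylor polynomial of degree $<s$ of $G(\cdot-z)$ at $x$. By Liouville's theorem,
$$r^sT_sf=W-\int G_{<s}(\cdot,z)\varphi(z)\,\xi(dz),$$
and $R_s(y,z)=r(y)^{-s}\big(G(y-z)-G_{<s}(y,z)\big)r(z)^{s+d-2}$. The subtracted term is a polynomial, so its product with $\xi$ is classical. The product formula for Wiener integrals gives the claim, with
$$m_s(y)=-r^{2-2\rho}\chi_0^2\,G_{<s}(y,y).$$
The expansion of $G$ in spherical harmonics gives
$$G_{<s}(y,y)=\frac{\lceil s\rceil}{4\pi r}\quad(d=3),\qquad G_{<s}(y,y)=\frac1{2\pi}\Big(-\log r+\sum_{1\le n<s}\frac1n\Big)\quad(d=2).$$
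Since $\rho<2-d/2$, the bound on $m_s$ follows. ∎

### 5.2. Verification of the operator bounds

**Theorem 5.2.** *Almost surely, Assumption 4.1 holds. In particular, the BPHZ model of white noise in dimensions two and three has loss $0$.*

*Proof.* We first fix $x$. Let $q_y:=Q_\lambda\delta_y$. The spherical harmonics of degree $n$ form a space of dimension $\lesssim1+n$. Hence $\|q_y\|_2^2$, which does not depend on $y$, is $\lesssim\lambda^2\tau$.

*Point 1.* The operator
$$\mathcal M_1:=Q_\lambda\zeta Q_\lambda=\int\varrho(y)\,q_y\otimes q_y\,\mathsf w(dy)$$
is a self-adjoint Gaussian series, with $\mathbb E\mathcal M_1^2=\|q_y\|_2^2\,Q_\lambda\varrho^2Q_\lambda$. The latter operator has norm $\lesssim\lambda^2\tau$ and trace $\lesssim(\lambda^2\tau)^2$. The non-commutative Khintchine inequality [LP91, Buc01] states that $\mathbb E\operatorname{tr}\mathcal M_1^{2p}\le C_p\operatorname{tr}(\mathbb E\mathcal M_1^2)^p$ for integers $p\ge1$. Therefore
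$$\big(\mathbb E\|\mathcal M_1\|^{2p}\big)^{1/2p}\lesssim_p\lambda\,\tau^{1/2+3/(2p)}. \tag{5.1}$$

*Points 2 and 3.* For a multiplier $A$, the quantity $[A]^2:=\int|A(y,z)|^2dm(z)$ does not depend on $y$. By Lemma 5.1, the operator in point 3 is $\mathcal M_3+Q_{2L}m_sQ_{2L}$, where
$$\mathcal M_3:=\iint\varrho(y)R_s(y,z)\varrho(z)\,q_y\otimes q_z:\!\mathsf w(dy)\mathsf w(dz)\!:,\qquad\lambda=2L.$$
By (2.3),
$$[R_s]^2\lesssim\sum_n\frac{1+n}{(n+s)^2|n-s|}\lesssim\frac{\log\tau}\tau .$$
The Wiener isometry for the Hilbert–Schmidt norm gives
$$\big(\mathbb E\|\mathcal M_3\|_{\rm HS}^2\big)^{1/2}\lesssim L^2\tau\,[R_s]\lesssim L^2\tau^{1/2}\sqrt{\log\tau}. \tag{5.2}$$
The deterministic part has norm $\lesssim\tau$.

In the same way, the operator in point 2 is the sum of
$$\mathcal M_2:=\iint\varrho(y)A(y,z)(\varrho z_*)(z)\,q_y\otimes q_y:\!\mathsf w(dy)\mathsf w(dz)\!:,\qquad A=(1-S_\nu)R_{s_*},\quad\lambda=2L^2,$$
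and of the compression by $Q_\lambda$ of the function $m_{s_*}z_*-\varrho^2z_*\,(S_\nu R_{s_*})(y,y)$. Since $|R_{s_*}|\lesssim(1+|\omega|+n)^{-2}$, this function is $O(\nu)=O(\tau/L)$, and $[A]^2\lesssim\nu^{-1}$. Thus
$$\big(\mathbb E\|\mathcal M_2\|_{\rm HS}^2\big)^{1/2}\lesssim L^4\tau\,\nu^{-1/2}=\tau L^{-1/2}. \tag{5.3}$$
By hypercontractivity, (5.2) and (5.3) hold for all moments.

*Uniformity in $x$.* In the coordinates $y-x$, each $\mathcal M_i(x)$ is the Wiener integral, against $\xi(x+\cdot)$, of a fixed square-integrable kernel with values in the Hilbert–Schmidt operators. For $\ell\in(0,1)$, cut this kernel off smoothly where $r(y)\lesssim\ell$ or $r(z)\lesssim\ell$, and compose its multiplier, if any, with $S_{1/\ell}$. This changes it by $O(\tau^C(\ell^b+\ell^{1/2}))$ in $L^2$. The new kernel is supported in a fixed ball and has Lipschitz constant $O((\tau/\ell)^C)$. Taking for $\ell$ a small power of $|x-x'|$, we obtain, for some $c>0$ and all $p$,
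$$\big(\mathbb E\|\mathcal M_i(x)-\mathcal M_i(x')\|_{\rm HS}^p\big)^{1/p}\lesssim_p\tau^C|x-x'|^c.$$

We apply Kolmogorov's continuity theorem and use a net in $B(0,1)$ of polynomially small mesh. This shows that a supremum over $x$ can be inserted in (5.1)–(5.3), for $p$-th moments, at the price of a factor $\tau^{C/p}$. It suffices to consider integer values of $\lambda$, so there are polynomially many pairs $(\lambda,s)$ for each $\tau$. For large $p$, Markov's inequality and the Borel–Cantelli lemma give the three bounds, almost surely, for all large $\tau$ and all rational $x$.

Finally, $f\mapsto\zeta f$ and $f\mapsto\zeta\diamond T_sf$ are bounded from $H^{k_0}(M)$ to $H^{-k_0}(M)$, uniformly in $x$. For $f\in C_c^\infty(M)$ they depend continuously on $x$, the second one by the formula for $T_sf$ in the proof of Lemma 5.1. By density, the matrix elements of the three operators are continuous in $x$. The bounds therefore hold for all $x$. ∎

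## 6. The Taylor series

We return to general $d$, $\alpha$, $\rho$ and to a model with loss $\varpi$. One may always take $\varpi=1-\rho$. In the setting of Section 5, one may almost surely take $\varpi=0$.

### 6.1. The multi-index model

As in [JZ23], a multi-index $\beta$ is a finitely supported function from $\mathbb N\sqcup(\mathbb N^d\setminus\{0\})$ to $\mathbb N$. We write $e_k$ and $e_{\mathbf n}$ for the unit multi-indices, and
$$\mathsf z^\beta:=\prod_k\mathsf z_k^{\beta_k}\prod_{\mathbf n}\mathsf z_{\mathbf n}^{\beta_{\mathbf n}},\qquad[\beta]:=\sum_k\beta_k,\qquad|\beta|:=\alpha[\beta]+\sum_{\mathbf n}|\mathbf n|\beta_{\mathbf n}.$$
Set $\boldsymbol\Pi_{x0}:=0$ and $\boldsymbol\Pi_{xe_{\mathbf n}}:=(y-x)^{\mathbf n}$. For all other $\beta$, set
$$\boldsymbol\Pi_{x\beta}:=I^-_{|\beta|}\Big(\sum_{k\ge0}\ \sum_{e_k+\beta_1+\dots+\beta_k=\beta}\boldsymbol\Pi_{x\beta_1}\cdots\boldsymbol\Pi_{x\beta_k}\Big). \tag{6.1}$$
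Let $\Pi_{x\beta}$ be the underlying function.

By Lemma 2.3, (6.1) is the usual hierarchy defining the recentred model, with $\chi$ as infrared cut-off; see [LOT23, §7] and [OST23]. For a continuous noise with its canonical lift, $\diamond$ is the ordinary product. For the BPHZ model it contains the counterterms.

By induction on $|\beta|$, each $\boldsymbol\Pi_{x\beta}$ extends across $x$ as an element of $\mathcal D$, and its equation holds on all of $\mathbb R^d$. Indeed, $\Pi_{x\beta}$ differs from the Newtonian potential of its source by a function which is harmonic on $M$ and bounded near $x$.

**Theorem 6.1.** *There is $C$ such that, for all $x\in B(0,1)$ and all $\beta$,*
$$\|\boldsymbol\Pi_{x\beta}\|_{(|\beta|)}\le C^{|\beta|}(1+|\beta|)^{\varpi[\beta]}.$$
*The number of $\beta$ with $|\beta|\le\tau$ and $\boldsymbol\Pi_{x\beta}\ne0$ is at most $C^\tau$.*

*Proof.* Expanding (6.1) writes $\boldsymbol\Pi_{x\beta}$ as a sum over planar weighted trees. They have $[\beta]$ nodes, all $A_v$ equal to $\mathbf 1$, and leaves $(y-x)^{\mathbf n}$ of norm at most $C^{|\mathbf n|}$. Such a tree of degree at most $\tau$ has at most $\tau/\alpha$ vertices, and its labels $\mathbf n$ have total length at most $\tau$. There are thus at most $C^\tau$ of them, and Proposition 3.1 applies to each. ∎

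### 6.2. Expansion of solutions

**Theorem 6.2.** *Let $U$ be a solution of (1.1) near $x\in\Omega$, with $a$ real analytic near $u(x)$, and put $\mathsf z_k:=a^{(k)}(u(x))/k!$. There is a unique family $(\mathsf z_{\mathbf n})$ such that, for every $\tau>0$,*
$$\mathsf R_\tau:=u-u(x)-\sum_{|\beta|<\tau}\mathsf z^\beta\Pi_{x\beta}=O(r^\tau).$$
*The polynomials $q_n:=\sum_{|\mathbf n|=n}\mathsf z_{\mathbf n}(y-x)^{\mathbf n}$ are harmonic. There are a constant $C$ and a neighbourhood of $x$, both independent of $\tau$, on which*
$$|\mathsf R_\tau|\le C^{1+\tau}(1+\tau)^{\varpi\tau/\alpha}\,r^\tau,\qquad\text{and}\qquad|\mathsf z_{\mathbf n}|\le C^{|\mathbf n|}(1+|\mathbf n|)^{\varpi|\mathbf n|/\alpha}.$$

*Proof.* If two families agree for $|\mathbf n|<n$, their truncated series at an order slightly above $n$ differ by the difference of their polynomials $q_n$. This difference must vanish, which proves uniqueness.

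*Localisation.* Let $\tilde U:=\vartheta\,(U-u(x))$, where $\vartheta$ is a cut-off equal to $1$ near $x$. We take its support so small that $\sup|\tilde u|$ is less than half the radius of convergence of $\sum\mathsf z_kv^k$. By point 2 of Proposition 2.1, $\|\tilde U\|_{(\sigma)}\lesssim1$ for $0\le\sigma\le\alpha$.

Let $F^{(k)}$ be the composition of $v\mapsto\sum_{j\ge k}\mathsf z_jv^{j-k}$ with $\tilde U$, and put $F:=F^{(0)}$. Point 1 of Proposition 2.1 and Cauchy's estimates give
$$F^{(k)}=\mathsf z_k+\tilde UF^{(k+1)},\qquad|\mathsf z_k|+\|F^{(k)}\|_{(0)}\le C^{k+1}. \tag{6.2}$$

The element $H:=\tilde U-I^-_\alpha F$ belongs to $\mathcal E_\alpha$. Near $x$ it is the lift of a harmonic function vanishing at $x$. Let $H_n$, for $n\ge1$, be the homogeneous Taylor components of this function, and put $H_{\ge\tau}:=H-\sum_{n<\tau}H_n$. By Cauchy's estimates for harmonic functions,
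$$\|H_n\|_{(n)}\le C^n,\qquad\|H_{\ge\tau}\|_{(\tau)}\le C^{\tau}\quad(\tau\ge\alpha). \tag{6.3}$$
We set $H_\tau=q_\tau=0$ when $\tau$ is not an integer.

*The recursion.* Let $\mathsf A:=(\alpha\mathbb N+\mathbb N)\setminus\{0\}$. As the $\mathsf z_{\mathbf n}$ get defined, we put
$$U_\sigma:=\sum_{|\beta|=\sigma}\mathsf z^\beta\boldsymbol\Pi_{x\beta},\qquad E_\tau:=\tilde U-\sum_{\sigma<\tau}U_\sigma,$$
$$F_\sigma:=\sum_k\mathsf z_k\sum_{\sigma_1+\dots+\sigma_k=\sigma}U_{\sigma_1}\cdots U_{\sigma_k},\qquad F_{\ge\sigma}:=F-\sum_{\sigma'<\sigma}F_{\sigma'}.$$
Here all $\sigma_i$ lie in $\mathsf A$, and $F_0=\mathsf z_0$. By (6.1), $U_\tau=q_\tau+I^-_\tau F_{\tau-\alpha}$. For $\sigma>0$, substitute (6.2) repeatedly, each time splitting $\tilde U$ at the degree which remains available. This gives
$$F_{\ge\sigma}=\sum_{k\ge0}\ \sum_{\sigma_1+\dots+\sigma_k<\sigma}F^{(k+1)}\,U_{\sigma_1}\cdots U_{\sigma_k}\,E_{\sigma-\sigma_1-\dots-\sigma_k}. \tag{6.4}$$

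We claim that the $q_n$ can be chosen harmonic and such that, for all $\tau\ge\alpha$,
$$E_\tau=H_{\ge\tau}+I^-_\tau F_{\ge\tau-\alpha}\in\mathcal E_\tau. \tag{6.5}$$
For $\tau=\alpha$ this is the definition of $H$. Suppose that it holds up to some $\tau\in\mathsf A$. Let $\tau'>\tau$ be at most the next element of $\mathsf A$, so that $\tau'\le\tau+\alpha$.

By (6.4), $F_{\ge\tau'-\alpha}\in\mathcal E_{\tau'-\alpha}$. Moreover $F_{\ge\tau-\alpha}=F_{\tau-\alpha}+F_{\ge\tau'-\alpha}$, so $F_{\ge\tau'-\alpha}$ also belongs to $\mathcal E_{\tau-\alpha}$. There is no integer in $(\tau,\tau')$. Lemma 2.3 and Liouville's theorem therefore show that $I^+_\tau$ and $I^-_{\tau'}$ agree on $F_{\ge\tau'-\alpha}$. They also show that
$$q_\tau:=H_\tau+(I^-_\tau-I^+_\tau)(F_{\ge\tau-\alpha}-F_{\tau-\alpha})$$
is a homogeneous harmonic polynomial of degree $\tau$, equal to zero if $\tau\notin\mathbb N$. With this choice, subtracting $U_\tau$ from (6.5) gives (6.5) at $\tau'$. This proves the claim.

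*The estimate.* We now have a closed system. It consists of (6.4), the definition of $F_\sigma$, the identity $E_\tau=\tilde U$ for $0<\tau\le\alpha$, formula (6.5) for $\tau>\alpha$, and
$$U_\tau=\begin{cases}I^-_\tau F_{\tau-\alpha},&\tau\notin\mathbb N,\\ H_\tau+I^+_\tau F_{\tau-\alpha}+(I^-_\tau-I^+_\tau)F_{\ge\tau-\alpha},&\tau\in\mathbb N.\end{cases}$$
Iterating it writes $E_\tau$ and $U_\tau$ as signed sums of planar weighted trees of degree $\tau$. Each vertex has type $E$ or $U$, and each node has at most one child of type $E$. A tree has at most $\tau/\alpha$ nodes and $O(1+\tau)$ vertices. By (6.2) and (6.3), the product of the norms of its decorations is at most $C^{1+\tau}$.

It remains to count these trees. The shape, and the term of the system used at each vertex, can be chosen in at most $C^{1+\tau}$ ways. The same holds for the integer parts of the degrees of the leaves.

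These data determine all degrees. Indeed, leaves of type $U$ have integer degree. Each leaf of type $E$ ends a line of vertices of type $E$, which starts at the root or at a child of a node of type $U$ and integer degree. Working from the leaves towards the root, this constraint fixes the fractional part of its degree.

Proposition 3.1 now gives
$$\|E_\tau\|_{(\tau)}+\|U_\tau\|_{(\tau)}\le C^{1+\tau}(1+\tau)^{\varpi\tau/\alpha}. \tag{6.6}$$
The same bound holds for $q_n=U_n-I^-_nF_{n-\alpha}$, which is again a sum of such trees. The coefficients of a homogeneous polynomial of degree $n$ are at most $C^n$ times its supremum on the unit sphere. This gives the bound on $\mathsf z_{\mathbf n}$. ∎

**Remark 6.3.** For an arbitrary model, optimising over $\tau$ shows that the best truncation of (1.2) has error $O\big(\exp(-c\,r^{-\alpha/(1-\rho)})\big)$.

### 6.3. The solution manifold

**Theorem 6.4.** *Let $\xi$ be white noise on $\mathbb R^d$ with $d\in\{2,3\}$, equipped with its BPHZ model, and let $0<\alpha<2-d/2$. Almost surely the following holds.*

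1. *There is $C$ such that $|\Pi_{x\beta}(y)|\le C^{|\beta|}|y-x|^{|\beta|}$ for all $\beta$, all $x\in B(0,1)$ and all $y\in\mathbb R^d$.*
2. *Let $x\in\Omega$ and $u_0\in\mathbb R$. Let $a$ be real analytic near $u_0$, and put $\mathsf z_k=a^{(k)}(u_0)/k!$. For every germ $q=\sum\mathsf z_{\mathbf n}(y-x)^{\mathbf n}$ of a harmonic function vanishing at $x$, the series*
$$u=u_0+\sum_\beta\mathsf z^\beta\,\Pi_{x\beta}$$
*converges absolutely and uniformly near $x$, and its sum solves (1.1).*
3. *The map $q\mapsto u$ is a bijection onto the germs at $x$ of solutions of (1.1) with $u(x)=u_0$.*

*Proof.* By Theorem 5.2 we may take $\varpi=0$. Point 1 is then contained in Theorem 6.1.

For point 2, let $B=B(x,\ell)$. If $|\beta|\ge2$, we claim that $\|\boldsymbol\Pi_{x\beta}\|_B\le(C\ell)^{|\beta|}$. Indeed, Theorem 6.1 gives $|\boldsymbol\Pi_{x\beta}(y)|_\eta\le C^{|\beta|}r^{|\beta|-\eta}$. It also gives the Hölder bound for pairs with $|y-z|<r(y)/2$, and for the other pairs that bound follows from the pointwise one. For the finitely many non-zero terms with $|\beta|<2$, point 2 of Proposition 2.1 gives $\|\boldsymbol\Pi_{x\beta}\|_B\lesssim\ell^\rho$.

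If $\boldsymbol\Pi_{x\beta}\ne0$, then $\sum_kk\beta_k$ is the number of edges of a tree of degree $|\beta|$, and so $|\mathsf z^\beta|\le C^{|\beta|}$. With the count in Theorem 6.1, we obtain
$$\sum_\beta|\mathsf z^\beta|\,\|\boldsymbol\Pi_{x\beta}\|_B\longrightarrow0\qquad(\ell\to0).$$
For small $\ell$, the series $U:=u_0+\sum\mathsf z^\beta\boldsymbol\Pi_{x\beta}$ thus converges absolutely in the Banach algebra of modelled distributions on $B$. So does the expansion of $a(U)=\sum\mathsf z_k(U-u_0)^k$ into monomials. We sum the equations (6.1), using the continuity of $\diamond$ and the fact that $\chi=1$ near $x$. This gives
$$-\Delta u=\xi\diamond a(U)-\Delta q=\xi\diamond a(U),$$
and $U$ is the lift of $u$.

The remainder of this series at order $\tau$ is $O(r^\tau)$. By the uniqueness in Theorem 6.2, $u$ determines $q$. Conversely, for any solution, Theorem 6.2 gives harmonic polynomials $q_n$ with $|\mathsf z_{\mathbf n}|\le C^{|\mathbf n|}$, hence a harmonic germ $q$. By (6.6), $E_\tau\to0$ on a fixed punctured neighbourhood of $x$. The solution is therefore the sum of the series associated with $q$. ∎

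**Corollary 6.5.** *Almost surely, the following holds for every real analytic $a$ and any two distinct solutions $u,\tilde u$ of (1.1) on a connected open subset of $\Omega$. At every point $x$ where $u(x)=\tilde u(x)$, there is a non-zero homogeneous harmonic polynomial $p$ in $y-x$, of some degree $n\ge1$, such that*
$$u-\tilde u=p+O(r^{n+\alpha}).$$

*Proof.* If the harmonic germs of $u$ and $\tilde u$ at $x$ differ, let $p$ be the lowest homogeneous term of their difference. Theorem 6.2 then gives the expansion. Otherwise $u=\tilde u$ near $x$, by Theorem 6.4.

It remains to show that the interior $\mathcal O$ of $\{u=\tilde u\}$ is empty. If it were not, connectedness would provide a ball contained in $\mathcal O$ which touches $\partial\mathcal O$ at a point $x'$ of the domain. The first case holds at $x'$. But the polynomial $p$ at $x'$ would then vanish on a half-space, which is impossible. ∎
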